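\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\collapse}{\mathrm{coNP}\subseteq\mathrm{NP}/\mathrm{poly}}

\title{\bf On Kernels for Feedback Vertex Set:\\ Superlinear but Subquadratic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number of vertices in kernels for the feedback vertex set problem ({\sc fvs}) on undirected graphs. The smallest known kernel has $2k^2+k$ vertices, and it has been open whether this number can be made linear, or even subquadratic. We answer both questions. Unless $\collapse$, every kernel for {\sc fvs} needs $\Omega(k^2\log k)$ bits, which is tight, and hence $\Omega(k\sqrt{\log k})$ vertices. On the other hand, for every $\epsilon>0$ we construct a kernel with $O(k^{5/3+\epsilon})$ vertices. Both results start from the analysis of the disjoint version of {\sc fvs} by Cao, Chen, and Liu: once the surviving part of a given feedback vertex set is fixed, only a small part of the graph matters. We treat the graph as a table of such parts, and ask what a kernel must spend to store the table.
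\end{abstract}

\section{Introduction}

Unless stated otherwise, graphs are simple and undirected, and logarithms have base 2. A set of vertices is a \emph{feedback vertex set} (FVS) if it meets every cycle. The {\sc fvs} problem asks, for a graph $G$ and an integer $k$, whether $G$ has a FVS with at most $k$ vertices. A \emph{kernel} for {\sc fvs} is a deterministic polynomial-time algorithm that maps $(G,k)$ to an equivalent instance $(G',k')$ whose size is bounded by a function of $k$ \cite{FLSZ}.

The first polynomial kernel for {\sc fvs} is due to Burrage et al.~\cite{Burrage}. Thomass\'e \cite{Thomasse} reached a quadratic number of vertices and edges, and Iwata \cite{Iwata} improved the constants and the running time (see Figure~\ref{fig:history}). On planar graphs a linear kernel is known \cite{BP}.

\begin{figure}[ht]
\centering
\begin{tabular}{llr}
\hline
{\bf Authors} & {\bf Number of vertices} & {\bf Year}\\
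\hline
Burrage et al.~\cite{Burrage} & $O(k^{11})$ & 2006\\
Bodlaender and van Dijk \cite{BvD} & $O(k^3)$ & 2010\\
Thomass\'e \cite{Thomasse} & $4k^2$ & 2010\\
Iwata \cite{Iwata} & $2k^2+k$ & 2017\\
This paper & $O(k^{5/3+\epsilon})$ & \\
\hline
Dell and van Melkebeek \cite{DvM} & not $O(k^{1-\epsilon})$ & 2014\\
This paper & not $o(k\sqrt{\log k})$ & \\
\hline
\end{tabular}
\caption{Bounds on kernels for {\sc fvs}. The last two hold unless $\collapse$.}
\label{fig:history}
\end{figure}

Lower bounds for kernels are usually proved under the assumption that $\collapse$ fails \cite{BDFH,FS}. Under this assumption, Dell and van Melkebeek \cite{DvM} showed that {\sc fvs} has no kernel of $O(k^{2-\epsilon})$ bits. This leaves room for a dense kernel on $O(k)$ vertices. Indeed, {\sc vertex cover} obeys the same lower bound and has a kernel with $2k$ vertices \cite{CKJ}. To our knowledge, it has remained open whether {\sc fvs} has a kernel with $O(k)$ vertices, and also whether it has one with $O(k^{2-\epsilon})$ vertices for some $\epsilon>0$.

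We show that the first answer is no, unless $\collapse$, and that the second answer is yes. Our kernel outputs a parameter $k'$ larger than $k$, as the definition permits. Our lower bound holds with no restriction on $k'$.

We now describe the approach. Cao, Chen, and Liu \cite{CCL} studied the disjoint version of {\sc fvs}, in which a FVS $F$ is given and may not be touched. They measure an instance by the budget $k$ together with the number of components of $G[F]$. A vertex that matters is either deleted, which spends budget, or kept, which merges components. So only $O(k+|F|)$ vertices matter, and the disjoint version has a linear kernel. They also single out the \emph{nice} vertices, which have degree 3 and all neighbors in $F$, and handle them in polynomial time.

In {\sc fvs} itself, we do not know which subset $S$ of $F$ survives, and different vertices matter for different $S$. The graph therefore behaves like a table, in which $S$ is the address and the small disjoint instance is the entry. This raises two questions: (1) how much information can the table hold, and must a kernel keep it all; and (2) with how few vertices can the table be stored and accessed?

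For question (1), we store an arbitrary Latin square of order about $k/3$ in the nice vertices. This is $\Theta(k^2\log k)$ bits, more than a graph on $O(k)$ vertices can hold. The usual composition arguments lose a factor $k^{\epsilon}$ and cannot detect the logarithm. Instead we hide the address in $O(\log k)$ short formulas, and show that a kernel that always merges two Latin squares yields certificates of unsatisfiability. The observation that a collision reveals something about a hidden address is due to Ishai, Kushilevitz, and Ostrovsky \cite{IKO}. Harnik and Naor \cite{HN} applied it to instance compression in order to build hash functions, and Liu and Vaikuntanathan \cite{LV} used a related entropy argument for private information retrieval. We combine the observation with a hybrid argument and the minimax theorem, the latter as in Drucker's work on compression \cite{Drucker}.

For question (2), we cut the forest $G-F$ into clusters of $O(k^{1/3})$ vertices. The measure of \cite{CCL} shows that only $O(k)$ clusters have to be inspected to verify a solution. We store the clusters in the \emph{edges} of the kernel, and provide vertices only to select some of them and to run the verification.

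In summary, this paper contains (i) an incompressibility theorem for a table lookup problem; (ii) the tight bound $\Theta(k^2\log k)$ on the bit size of kernels for {\sc fvs}, which excludes a linear number of vertices; (iii) a verification procedure for {\sc fvs} that reads a small part of the graph; and (iv) a kernel with $O(k^{5/3+\epsilon})$ vertices obtained from (iii).

\section{{\sc latin-lookup} and its incompressibility}

Let $m=2^b$ and $c=3b$, and identify $[m]$ with $\{0,1\}^b$. A \emph{Latin square} of order $m$ is a set $\Lambda\subseteq[m]^3$ such that, for any two of the three coordinates and any values for them, exactly one triple of $\Lambda$ has these values. Thus $|\Lambda|=m^2$. The number of Latin squares of order $m$ is at least
\begin{equation}\label{eq:latin}
 (m!)^{2m}/m^{m^2}\ \ge\ (m/e^2)^{m^2}
\end{equation}
(see \cite[Chapter 17]{vLW}). We read a triple as a string $J=J_1\cdots J_c\in\{0,1\}^c$.

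Fix a standard binary encoding of 3-CNF formulas. An \emph{$n$-key} is an array $x=(x_{i,\beta})$ of $2c$ such formulas, each of length $n$, where $1\le i\le c$ and $\beta\in\{0,1\}$. A triple $J$ is \emph{open} for $x$ if $x_{i,J_i}$ is satisfiable for every $i$.

\begin{quote}
{\sc latin-lookup}. Given an $n$-key $x$ and a Latin square $\Lambda$ of order $m$, decide whether some triple of $\Lambda$ is open for $x$.
\end{quote}

\begin{definition}
A \emph{compression} of a decision problem is a polynomial-time computable map from instances to bit strings under which no YES-instance has the same image as a NO-instance.
\end{definition}

Every kernel is a compression. In this section we fix a compression $g$ of {\sc latin-lookup}. We say that a key $x$ \emph{refutes} a triple $J$ if there are Latin squares $\Lambda$ and $\Lambda'$ of order $m$ with
\[
 J\in\Lambda,\qquad J\notin\Lambda',\qquad g(x,\Lambda)=g(x,\Lambda').
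\]
Given $\Lambda$ and $\Lambda'$, these conditions can be checked in time polynomial in $n$ and $m$.

\begin{lemma}\label{lem:refute}
Let $x$ be a key.
\begin{enumerate}
\item[(a)] If $J$ is the only open triple for $x$, then $x$ does not refute $J$.
\item[(b)] If the map $\Lambda\mapsto g(x,\Lambda)$ is not injective, then $x$ refutes some triple.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), $(x,\Lambda)$ is a YES-instance exactly when $J\in\Lambda$. So a square that contains $J$ and a square that does not have different images. In (b), take distinct $\Lambda$ and $\Lambda'$ with the same image. Both have $m^2$ triples, so $\Lambda\setminus\Lambda'$ is not empty, and $x$ refutes each of its triples.
\end{proof}

A \emph{test} consists of an $n$-key $x$, a triple $J$, and an index $h$ with $1\le h\le c$. A formula $u$ of length $n$ \emph{passes} the test if the key obtained from $x$ by putting $u$ in place of $x_{h,J_h}$ refutes $J$. Let $\gamma=1/(cm^3)$.

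\begin{lemma}\label{lem:hybrid}
Fix $n$ and $m$, and suppose that for no $n$-key $x$ is the map $\Lambda\mapsto g(x,\Lambda)$ injective. Let $D_0$ and $D_1$ be probability distributions on the unsatisfiable and on the satisfiable formulas of length $n$, respectively. Then there is a test for which
\[
 \Pr_{u\sim D_0}[u\text{ passes}]-\Pr_{u\sim D_1}[u\text{ passes}]\ \ge\ \gamma .
\]
\end{lemma}

\begin{proof}
For $0\le h\le c$, define experiment $h$ as follows. Choose $J\in\{0,1\}^c$ uniformly. Then choose the entries of $x$ independently: $x_{i,J_i}$ from $D_1$ for $i\le h$, and all other entries from $D_0$. Let $p_h$ be the probability that $x$ refutes $J$.

In experiment $0$, the triple $J$ is independent of $x$. Hence $p_0\ge 2^{-c}=1/m^3$ by Lemma~\ref{lem:refute}(b). In experiment $c$, the triple $J$ is the only open one. Hence $p_c=0$ by Lemma~\ref{lem:refute}(a). It follows that $p_{h-1}-p_h\ge\gamma$ for some $h\ge1$.

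Experiments $h-1$ and $h$ differ only in whether $x_{h,J_h}$ is drawn from $D_0$ or from $D_1$. So $p_{h-1}-p_h$ is the average, over the choice of $J$ and of the other entries of $x$, of the difference in the statement for the test $(x,J,h)$. Some choice attains at least the average.
\end{proof}

\begin{theorem}\label{thm:lookup}
Let $\delta>0$. Suppose that {\sc latin-lookup} has a compression whose output has at most $(1-\delta)m^2\log m$ bits whenever $m$ is sufficiently large and $n\le\sqrt m$. Then $\collapse$.
\end{theorem}

\begin{proof}
We give a nondeterministic polynomial-time algorithm with polynomial advice that accepts exactly the unsatisfiable 3-CNF formulas. Consider a sufficiently large length $n$. We may assume that there are both satisfiable and unsatisfiable formulas of this length. Let $m$ be the least power of two with $m\ge n^2$. The compression has fewer than $2m^{(1-\delta)m^2}$ possible outputs, which by (\ref{eq:latin}) is less than the number of Latin squares. So Lemma~\ref{lem:hybrid} applies.

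Consider the following finite zero-sum game. One player picks an unsatisfiable formula $u_0$ and a satisfiable formula $u_1$, both of length $n$. The other player picks a test, and receives $[u_0\text{ passes}]-[u_1\text{ passes}]$. Given a mixed strategy of the first player, apply Lemma~\ref{lem:hybrid} to its two marginals. This gives a test with expected payoff at least $\gamma$. By the minimax theorem, there is a single distribution on tests whose passing probabilities $P(u)$ satisfy
\[
 P(u_0)-P(u_1)\ge\gamma\qquad\text{for all unsatisfiable $u_0$ and all satisfiable $u_1$.}
\]

Draw $r=\lceil 9n/\gamma^2\rceil$ tests independently from this distribution. By Hoeffding's inequality, the fraction of them passed by a given formula $u$ differs from $P(u)$ by more than $\gamma/3$ with probability at most $2e^{-2n}$. There are at most $2^n$ formulas, so for some list of $r$ tests this happens for no formula. Every unsatisfiable formula passes strictly more tests of this list than every satisfiable formula. Let $\theta$ be the least number of them passed by an unsatisfiable formula.

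The advice consists of the list and the number $\theta$. It has polynomial length, because $m<2n^2$. On input $u$, the algorithm guesses $\theta$ positions of the list. For each of them it guesses and checks two Latin squares showing that $u$ passes the test. It has an accepting computation if and only if $u$ is unsatisfiable.
\end{proof}

\section{A tight lower bound for {\sc fvs}}

We now express an instance $(x,\Lambda)$ of {\sc latin-lookup} as an instance of {\sc fvs} whose parameter is about $3m$. First we build a graph $H$ from the key $x$ alone.
\begin{enumerate}
\item For each coordinate $r\in\{1,2,3\}$, take a clique on the vertices $(r,a)$, $a\in[m]$.
\item For each clause of each entry $x_{i,\beta}$, take a clique with one vertex for each literal of the clause and one \emph{spare} vertex. Join any two vertices that represent complementary literals of the same entry.
\item Write $i=(r-1)b+j$ with $1\le j\le b$. Join each spare vertex of $x_{i,\beta}$ to all vertices $(r,a)$ for which the $j$th bit of $a$ is $\beta$.
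\end{enumerate}
Let $q$ be the number of cliques taken in steps 1 and 2. They partition $V(H)$. A \emph{transversal} is an independent set of $H$ that meets all $q$ of them. A transversal \emph{selects} the triple $(a_1,a_2,a_3)$ if it contains $(1,a_1)$, $(2,a_2)$, and $(3,a_3)$.

\begin{lemma}\label{lem:transversal}
A triple $J$ is open for $x$ if and only if some transversal selects it.
\end{lemma}

\begin{proof}
A transversal that selects $J$ contains no spare vertex of $x_{i,J_i}$. So it picks a literal from each clause of this formula, and no two of these literals are complementary. Thus $x_{i,J_i}$ is satisfiable for every $i$.

Conversely, let $J$ be open, and fix a satisfying assignment for each $x_{i,J_i}$. Take the three vertices of $J$, a true literal from each clause of each $x_{i,J_i}$, and all spare vertices of the other entries. These vertices form a transversal.
\end{proof}

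The graph $G$ is obtained from $H$ by adding two kinds of vertices. For each edge of $H$, we add a \emph{tip} adjacent to both of its ends. For each $J=(a_1,a_2,a_3)\in\Lambda$, we add a vertex $v_J$ adjacent to $(1,a_1)$, $(2,a_2)$, and $(3,a_3)$. The set $V(H)$ is a FVS of $G$, and the vertices $v_J$ are nice with respect to it. Let $k=|V(H)|-q$. A formula of length $n$ has at most $n$ occurrences of literals, so
\begin{equation}\label{eq:k}
 3m-3\ \le\ k\ \le\ 3m+6n\log m .
\end{equation}

\begin{lemma}\label{lem:reduction}
The graph $G$ has a FVS of size at most $k$ if and only if some triple of $\Lambda$ is open for $x$.
\end{lemma}

\begin{proof}
Let $J\in\Lambda$ be open, and let $I$ be a transversal that selects it. Delete the $k$ vertices of $V(H)\setminus I$. Since $I$ is independent, no edge of $H$ remains, and every tip has at most one remaining neighbor. A triple $J'\ne J$ of $\Lambda$ agrees with $J$ in at most one coordinate, so $v_{J'}$ also has at most one remaining neighbor. Apart from such vertices of degree at most one, we are left with a star centered at $v_J$ and isolated vertices. So the remaining graph is a forest.

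Conversely, let $Y$ be a FVS with $|Y|\le k$. Every cycle through a tip passes through both of its neighbors, so we may replace each tip in $Y$ by a neighbor. Then $Y$ contains an end of every edge of $H$, and hence it misses at most one vertex of each of the $q$ cliques. This already accounts for $k$ vertices. Therefore $Y\subseteq V(H)$, and $V(H)\setminus Y$ is a transversal. By Lemma~\ref{lem:transversal}, the triple $J$ that it selects is open.

For each pair of coordinates, $\Lambda$ has a triple that agrees with $J$ on this pair. If $J\notin\Lambda$, these three triples are distinct. Their nice vertices and the three vertices of $J$ then form a cycle of length six in $G-Y$, which is impossible. So $J\in\Lambda$.
\end{proof}

\begin{theorem}\label{thm:lower}
Let $0<\epsilon<1/9$. Unless $\collapse$, the {\sc fvs} problem has no compression whose output has at most $(1/9-\epsilon)k^2\log k$ bits for all sufficiently large $k$.
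\end{theorem}

\begin{proof}
Apply such a compression to the instance $(G,k)$ constructed from $(x,\Lambda)$. By Lemma~\ref{lem:reduction}, this is a compression of {\sc latin-lookup}. If $n\le\sqrt m$, then $k=(3+o(1))m$ by (\ref{eq:k}), and the output has at most $(1-9\epsilon+o(1))m^2\log m$ bits. Now apply Theorem~\ref{thm:lookup} with $\delta=\epsilon$.
\end{proof}

\begin{corollary}\label{cor:lower}
Unless $\collapse$, the {\sc fvs} problem has no kernel with $o(k\sqrt{\log k})$ vertices, and no kernel with $o(k^2)$ edges. In particular, it has no kernel with $O(k)$ vertices. This holds even if the output may be a multigraph.
\end{corollary}

\begin{proof}
Without changing the answer, we can remove isolated vertices from the output, reduce edge multiplicities to at most two, and reduce $k'$ to at most the number of vertices. An instance with $N$ vertices and $M$ edges can then be written with $O(N^2+1)$ bits, and also with $O((M+2)\log(M+2))$ bits. Either kind of kernel would thus give a compression to $o(k^2\log k)$ bits.
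\end{proof}

The kernels of \cite{Thomasse,Iwata} have $O(k^2)$ edges and take $O(k^2\log k)$ bits. So Theorem~\ref{thm:lower} and the edge bound of Corollary~\ref{cor:lower} are tight up to constant factors.

\section{A verification algorithm for {\sc fvs}}\label{sec:verify}

We turn to the upper bound. We begin with two known results.

\begin{proposition}[\cite{Thomasse,Iwata}]\label{prop:quadratic}
An instance $(G,k)$ of {\sc fvs} can be reduced in polynomial time to an equivalent instance with parameter at most $k$, on a multigraph with $O(k^2)$ vertices and edges.
\end{proposition}

\begin{proposition}[\cite{BBF}]\label{prop:approx}
A FVS of at most twice the minimum size can be found in polynomial time.
\end{proposition}

We may assume that $k$ exceeds any fixed constant, since otherwise the instance can be solved directly. Apply Proposition~\ref{prop:quadratic}, and add disjoint triangles to bring the parameter back to $k$. Subdividing an edge does not change the minimum size of a FVS, so we can make the graph simple. By Proposition~\ref{prop:approx}, we either recognize a NO-instance or find a FVS $F$ with $|F|\le2k$. Subdivide the edges inside $F$. From now on, $G$ has $O(k^2)$ vertices and edges, and $F$ is an independent FVS. We call the vertices of $F$ \emph{hubs}. Let $s=\lceil k^{1/3}\rceil$.

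We turn $G$ into a rooted tree $T$. Start with the forest $G-F$, and add a root $\rho$ adjacent to one vertex of each component. For each edge $av$ of $G$ with $a\in F$, attach a new leaf to $v$. This leaf is a \emph{port}, and $a$ is \emph{its hub}. The edges of $G$ correspond bijectively to the edges of $T-\rho$.

A \emph{cluster} is a nonempty set $Q\subseteq V(T)\setminus\{\rho\}$ together with a vertex $t(Q)\notin Q$, its \emph{top}, such that the parent of every vertex of $Q$ lies in $Q\cup\{t(Q)\}$. The components of $T[Q]$ are the \emph{branches} of $Q$.

\begin{lemma}\label{lem:clusters}
In polynomial time, $V(T)\setminus\{\rho\}$ can be partitioned into $O(k^2/s)$ clusters of at most $2s$ vertices each, such that a cluster containing the top of another cluster has only one branch.
\end{lemma}

\begin{proof}
As long as the tree has at least $s$ vertices besides $\rho$, take a deepest vertex $t$ with at least $s$ proper descendants. The subtree of each child of $t$ has at most $s$ vertices. Collect such subtrees until they have at least $s$ vertices in total, and remove them as a cluster with top $t$. At the end, the remaining vertices other than $\rho$, if any, form a cluster with top $\rho$.

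This gives at most $|V(T)|/s+1$ clusters, and at most as many tops. Now make each branch that contains a top into a cluster of its own, with the same top as before. The set of tops does not change, and the number of clusters at most doubles.
\end{proof}

Fix this partition, and let $X$ be the set of tops. No port is a top. An edge of $G$ \emph{belongs} to the cluster that contains the lower end of the corresponding edge of $T$. Note that a vertex of $Q$ with a child outside $Q$ is in $X$.

Consider a set $Y\subseteq V(G)$, and let $S=F\setminus Y$. A port is \emph{live} if its hub is in $S$. For a cluster $Q$ disjoint from $Y$, define its set of \emph{terminals} by
\[
 R(Q)=(Q\cap X)\ \cup\ \bigl(\{t(Q)\}\setminus(Y\cup\{\rho\})\bigr).
\]
If $R(Q)\ne\emptyset$, then $Q\cup R(Q)$ induces a subtree of $T$, because either it contains $t(Q)$ or $Q$ has only one branch. In this case we call this subtree the only \emph{unit} of $Q$. If $R(Q)=\emptyset$, the units of $Q$ are its branches.

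\begin{definition}
A cluster is \emph{critical} for $Y$ if it meets $Y$, or if it is disjoint from $Y$ and has a unit with at least two live ports.
\end{definition}

The next lemma is the counting argument of \cite{CCL}, applied to clusters instead of vertices: a critical cluster either spends budget or merges two components on $S$.

\begin{lemma}\label{lem:measure}
If $Y$ is a FVS of size at most $k$, then at most $3k$ clusters are critical for $Y$.
\end{lemma}

\begin{proof}
At most $k$ clusters meet $Y$. For each other critical cluster, take a path between two live ports in one of its units. It corresponds to a walk in $G-Y$ with both ends in $S$ and no repeated edge. These walks are edge-disjoint, since their edges belong to different clusters.

Start with the edgeless graph on $S$, and for each walk add an edge joining its ends. No cycle or loop can arise, for the corresponding walks would form a nonempty subgraph of the forest $G-Y$ in which all degrees are even. So each walk decreases the number of components by one, and there are at most $|S|\le2k$ walks.
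\end{proof}

A verifier can afford to read the critical clusters. It must also make sure that the other clusters are harmless, without reading them. For this we prepare some data, none of which depends on $Y$.

Partition the ports of each hub into as few \emph{blocks} of size at most $s$ as possible. There are $O(k^2/s+k)=O(k^{5/3})$ blocks. Give all vertices, branches, clusters, and blocks names of $O(\log k)$ bits. The \emph{code} of a port consists of the name of its hub followed by its own name. The codes are distinct and have a common length $\lambda=O(\log k)$.
\begin{itemize}
\item The \emph{skeleton} lists $k$, the hubs, the top of each cluster, the cluster of each vertex of $X\setminus\{\rho\}$, and the hub of each block. It has $O(k^{5/3}\log k)$ bits.
\item The \emph{record} of a cluster lists its vertices, their parents, and the hubs of its ports. The record of a block lists its ports, each with the names of its branch and its cluster. Each record begins with its own name. There are $O(k^{5/3})$ records, and we pad them to a common length $\ell=O(s\log k)$.
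\item The \emph{probes} are the following subsets of $F$. For a block $B$, the probe $N(B)$ consists of the hubs of all ports $p'$ that lie in the same branch as some port $p\in B$ with $p\ne p'$. For a cluster $Q$, an index $1\le j\le\lambda$, and a bit $\beta$, the probe $N(Q,j,\beta)$ consists of the hubs of the ports in $Q$ whose code has $j$th bit $\beta$. There are $O(k^{5/3}\log k)$ probes.
\end{itemize}
The probes of a cluster are the standard binary scheme of group testing for locating a single item.

\begin{definition}
A \emph{certificate} consists of a set $S\subseteq F$, a set of \emph{marked} probes, each of which is disjoint from $S$, and a set of \emph{loaded} records.
\end{definition}

The nondeterministic algorithm in Figure~\ref{fig:verify} checks a certificate. It is told which probes are marked, but it does not see their elements. Using sorting and graph search, it runs in time linear in the length of its input, up to polylogarithmic factors.

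\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.92\textwidth}\small
{\bf Algorithm Verify}\\
{\sc input}: the skeleton, the set $S$, one bit per probe telling whether it is marked, and the loaded records.\\
{\sc output}: ``accept'' or ``reject.''
\begin{enumerate}\itemsep0pt
\item let $\cal O$ be the set of clusters whose records are loaded;\\
guess a set $Y_0$ of vertices in clusters of $\cal O$, none of them a port;\\
$Y=Y_0\cup(F\setminus S)$; \ {\bf if} $|Y|>k$ {\bf then} reject;
\item {\bf for} each block $B$ of a hub in $S$ {\bf do}\\
\hspace*{4mm}{\bf if} $N(B)$ is not marked and the record of $B$ is not loaded {\bf then} reject;
\item {\bf if} two distinct ports from loaded blocks of hubs in $S$ lie in the same branch of a cluster outside $\cal O$ {\bf then} reject;
\item let $D$ be the graph formed by the edges of $G-Y$ that belong to clusters of $\cal O$;
\item {\bf for} each cluster $Q\notin\cal O$ with $R(Q)\ne\emptyset$ {\bf do}\\
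5.1\hspace*{3mm}add to $D$ a new vertex $z_Q$ and edges from $z_Q$ to all vertices of $R(Q)$;\\
5.2\hspace*{3mm}{\bf if} some probe $N(Q,j,\beta)$ is not marked {\bf then}\\
\hspace*{11mm}guess $w\in\{0,1\}^\lambda$ that begins with the name of a hub $a\in S$;\\
\hspace*{11mm}{\bf if} $N(Q,j,1-w_j)$ is marked for all $j$ {\bf then} add the edge $z_Qa$ to $D$ {\bf else} reject;
\item {\bf if} $D$ is a forest {\bf then} accept {\bf else} reject.
\end{enumerate}
\end{minipage}}
\caption{Verifying a certificate for {\sc fvs}.}
\label{fig:verify}
\end{figure}

The following lemma explains the graph $D$.

\begin{lemma}\label{lem:replace}
Let $Y\subseteq V(G)$, and let $\cal O$ be a set of clusters that includes all critical ones. Let $D^*$ consist of the edges of $G-Y$ that belong to clusters of $\cal O$ and, for each $Q\notin\cal O$ with $R(Q)\ne\emptyset$, a star joining a new vertex $z_Q$ to $R(Q)$ and to the hub of the live port of $Q$, if there is one. Then $G-Y$ is a forest if and only if $D^*$ is.
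\end{lemma}

\begin{proof}
Consider the edges of $G-Y$ that belong to a cluster $Q\notin\cal O$. Among their ends, only terminals of $Q$ and hubs can be incident to edges that belong to other clusters.

If $R(Q)=\emptyset$, each branch of $Q$ has at most one live port. Its edges therefore form a tree that meets the rest of $G-Y$ in at most one vertex. They lie on no cycle and can be removed.

If $R(Q)\ne\emptyset$, the unit of $Q$ has at most one live port. Delete its other ports, which are leaves, and replace the live port by its hub. The result is a subtree of $G-Y$ that has exactly the edges under consideration and contains all terminals of $Q$. Replacing a subtree by another tree with the same attachment vertices does not affect whether a graph is acyclic. Making these replacements one at a time gives $D^*$, up to isolated vertices.
\end{proof}

\begin{theorem}\label{thm:verify}
If the algorithm {\rm Verify} accepts some certificate, then $G$ has a FVS of size at most $k$. Conversely, if $G$ has such a FVS, then {\rm Verify} accepts a certificate with at most $3k+6ks$ loaded records.
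\end{theorem}

\begin{proof}
Consider an accepting computation and its set $Y$. Then $|Y|\le k$ and $F\setminus Y=S$. We show that no cluster $Q\notin\cal O$ is critical. By step 1, $Q$ is disjoint from $Y$.

Suppose that a branch of $Q$ has two live ports $p$ and $p'$. The probe of the block of $p$ contains the hub of $p'$. It thus meets $S$ and is not marked. By step 2, the block of $p$ is loaded, and by symmetry so is the block of $p'$. But then step 3 rejects. Hence $Q$ is not critical if $R(Q)=\emptyset$.

Now let $R(Q)\ne\emptyset$. If $Q$ has a live port with code $y$, then no probe $N(Q,j,y_j)$ is marked. So step 5.2 must guess $w=y$, and it adds the edge from $z_Q$ to the hub of this port. Since codes are distinct, $Q$ has at most one live port and is not critical.

Thus Lemma~\ref{lem:replace} applies, and we have also shown that $D$ contains $D^*$. As $D$ is a forest, $Y$ is a FVS.

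Conversely, let $Y$ be a FVS of size at most $k$, and let $S=F\setminus Y$. Mark all probes that are disjoint from $S$. Load the records of the critical clusters, and of those blocks $B$ of hubs in $S$ for which $N(B)$ meets $S$. By Lemma~\ref{lem:measure}, at most $3k$ clusters are loaded. Each loaded block contains a live port that shares its branch with another live port, and this branch lies in a critical cluster. The blocks are disjoint, and the critical clusters have at most $6ks$ vertices in total. So at most $6ks$ blocks are loaded.

Let step 1 guess $Y_0=Y\setminus F$. Step 2 does not reject, by the choice of the loaded blocks. Step 3 does not reject, because all critical clusters are loaded. A cluster considered in step 5 has at most one live port. If it has none, all its probes are marked. If it has one, let step 5.2 guess its code $w$; then all probes $N(Q,j,1-w_j)$ are marked. The computation ends with $D=D^*$, and it accepts by Lemma~\ref{lem:replace}.
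\end{proof}

\section{A subquadratic kernel for {\sc fvs}}

It remains to express the existence of an accepted certificate as a small instance of {\sc fvs}. We go through satisfiability, where clauses with two literals will cost no vertices.

\begin{lemma}\label{lem:sat}
Let $\Phi$ be a 3-CNF formula with $n_1$ variables and $n_2$ clauses. Let $\Psi$ be any conjunction of clauses on these variables, each with two literals of distinct variables. In polynomial time one can construct an instance of {\sc fvs} with at most $4n_1+6n_2$ vertices that is a YES-instance if and only if $\Phi\wedge\Psi$ is satisfiable.
\end{lemma}

\begin{proof}
We first build a graph $H$ as in the textbook reduction to independent set. For each variable, take two adjacent vertices, named by its two literals. For each clause of $\Phi$, take a clique with one vertex for each literal $y$ of the clause, and join this vertex to the vertex named $\neg y$. For each clause $y\vee y'$ of $\Psi$, join the vertices named $\neg y$ and $\neg y'$. Let $q=n_1+n_2$. An independent set of size $q$ picks a truth assignment that satisfies $\Psi$, together with a true literal in each clause of $\Phi$, and every such choice is independent. So the independence number satisfies $\alpha(H)\ge q$ exactly when $\Phi\wedge\Psi$ is satisfiable.

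Obtain $G'$ from $H$ by replacing each vertex by two adjacent copies, and each edge by the four edges between the copies of its ends. Then $\alpha(G')=\alpha(H)$. Forests are bipartite, so an induced forest of $G'$ has at most $2\alpha(H)$ vertices. The copies of a maximum independent set of $H$ induce a matching on exactly that many vertices. Hence $G'$ has a FVS of size at most $k'=2|V(H)|-2q$ if and only if $\alpha(H)\ge q$.
\end{proof}

We use two more known results. The first combines the simulation of nondeterministic random access machines by Turing machines, due to Gurevich and Shelah, with the simulation of Turing machines by circuits, due to Pippenger and Fischer.

\begin{proposition}[\cite{GS,PF}]\label{prop:ram}
Fix a nondeterministic random access machine that runs in time $L\log^{O(1)}L$ on inputs of length $L$, under logarithmic cost. Given $L$, one can construct in time polynomial in $L$ a 3-CNF formula $\Phi(u,z)$ with $L\log^{O(1)}L$ variables and clauses, such that $u\in\{0,1\}^L$ is accepted if and only if $\Phi(u,z)$ holds for some $z$.
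\end{proposition}

The second is a weak form of the expander construction of Guruswami, Umans, and Vadhan.

\begin{proposition}[\cite{GUV}]\label{prop:guv}
Fix $\eta>0$. Given $2\le K\le W$, one can construct in time polynomial in $W$ a bipartite graph with $W$ left vertices, each of degree $\log^{O(1)}W$, and $K^{1+\eta}\log^{O(1)}W$ right vertices, in which every set $A$ of at most $K$ left vertices has at least $|A|$ neighbors.
\end{proposition}

By Hall's theorem, any $K$ or fewer left vertices of this graph can be matched to distinct right vertices.

\begin{theorem}\label{thm:upper}
For every fixed $\epsilon>0$, the {\sc fvs} problem has a kernel with $O(k^{5/3+\epsilon})$ vertices.
\end{theorem}

\begin{proof}
Compute the skeleton, the records, and the probes of Section~\ref{sec:verify}. Let $W=O(k^{5/3})$ be the number of records, and let $K=\min\{W,3k+6ks\}=O(k^{4/3})$. Take the graph of Proposition~\ref{prop:guv} with $\eta=\epsilon/2$. Identify its left vertices with the records, and call its right vertices \emph{slots}. Consider bit strings $u$ made of the following parts:
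\begin{enumerate}\itemsep0pt
\item[(a)] the skeleton, and the list of edges of the bipartite graph;
\item[(b)] a bit $\sigma_a$ for each hub $a$, which means $a\in S$;
\item[(c)] a bit $\mu_N$ for each probe $N$, which means that $N$ is marked;
\item[(d)] a bit $\pi_{r,h}$ for each edge $rh$ of the bipartite graph, which means that record $r$ is loaded into slot $h$;
\item[(e)] bits $y_{h,1},\ldots,y_{h,\ell}$ for each slot $h$, which are its contents.
\end{enumerate}
Parts (a)--(d) have $k^{5/3}\log^{O(1)}k$ bits. Part (e) has $k^{(4/3)(1+\eta)}\cdot k^{1/3}\log^{O(1)}k$ bits. So the total length is $L\le k^{5/3+2\epsilon/3}\log^{O(1)}k$.

Let $\Psi$ consist of the following clauses. For each probe $N$ and each $a\in N$, take $\neg\mu_N\vee\neg\sigma_a$. For each edge $rh$ and each $j\le\ell$, take $\neg\pi_{r,h}\vee y_{h,j}$ if the $j$th bit of record $r$ is 1, and $\neg\pi_{r,h}\vee\neg y_{h,j}$ otherwise. If $u$ satisfies $\Psi$, then the marked probes are disjoint from $S$, and slot $h$ holds record $r$ whenever $\pi_{r,h}=1$. Thus $u$ describes a certificate. Conversely, every certificate with at most $K$ loaded records is described by a string that satisfies $\Psi$, because its records can be matched to distinct slots.

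Consider the machine that reads $u$, takes as loaded records the contents of the slots $h$ with some $\pi_{r,h}=1$, and runs Verify. This machine does not depend on $G$. It runs in time $L\log^{O(1)}L$, where a clock enforces the bound on malformed inputs. Let $\Phi$ be its formula from Proposition~\ref{prop:ram}, together with unit clauses that fix part (a). By Theorem~\ref{thm:verify}, $\Phi\wedge\Psi$ is satisfiable if and only if $G$ has a FVS of size at most $k$.

Lemma~\ref{lem:sat} now gives an equivalent instance of {\sc fvs} with $L\log^{O(1)}L=O(k^{5/3+\epsilon})$ vertices. All steps take deterministic polynomial time.
\end{proof}

\section{Concluding remarks}

Unless $\collapse$, the optimal kernel size for {\sc fvs} is $\Theta(k^2\log k)$ when counted in bits and $\Theta(k^2)$ when counted in edges. Counted in vertices, it lies between $\Omega(k\sqrt{\log k})$ and $O(k^{5/3+\epsilon})$, and we have not determined the exponent. Since the bound on bits is tight, a better lower bound on vertices would have to use more about the output graph than the length of its description.

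The exponent $5/3$ balances the $O(k^2/s)$ clusters and blocks against the $O(ks)$ loaded blocks of size $s$. The loaded blocks are needed because a cluster that contains a solution vertex may have many live ports. A cheaper treatment of such clusters would improve Theorem~\ref{thm:upper}. Our kernel also re-encodes the instance, and its parameter $k'$ is of the same order as its number of vertices. We do not know whether $O(k^{2-\epsilon})$ vertices can be achieved with $k'\le k$.

Finally, in the graphs of Section 3, every vertex outside the FVS $V(H)$ has degree at most three. For such graphs the disjoint version is solvable in polynomial time \cite{CCL}, so the structures that are easiest for branching already rule out a linear kernel. The argument of Section 2 uses little about Latin squares: they are numerous, they are easy to recognize, and two of them can be told apart at a short address. It may therefore decide logarithmic factors in the kernel sizes of other problems as well.

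\end{document}
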